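\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\O{{\mathcal O}}
\def\G{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\X{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\m{{\mathfrak m}}
\def\n{{\mathfrak n}}
\def\et{{\mathrm{et}}}
\def\ve{\varepsilon}
\DeclareMathOperator{\coh}{H}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Non-vanishing of Artin--Schreier Twists]{Non-vanishing of Artin--Schreier Twists of Abelian Varieties over Function Fields}
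\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For an abelian variety over a global function field of odd characteristic, we prove that the central $L$-value is non-zero for $100\%$ of the twists by Artin--Schreier characters ramified at a given place of potentially ordinary reduction.
\end{abstract}
\maketitle

\section{Introduction}
The central $L$-value of an abelian variety is expected to be non-zero for almost all twists by characters of a fixed order, unless a root number forces it to vanish. For quadratic twists of elliptic curves this is part of Goldfeld's conjecture; for higher orders see \cite{dfk,cdll}. Over a function field of characteristic $p$ the problem has a wild case, in which $p$ divides the order. This paper settles that case, for odd $p$, when the conductor grows at one potentially ordinary place.

Let $K$ be a global function field with constant field $\F_q$ of characteristic $p$, and let $v$ be a place of $K$. An abelian variety $A/K$ is \emph{potentially ordinary at $v$} if, over a finite separable extension of $K_v$, it has semi-abelian reduction with ordinary abelian part. Fix a positive multiple $m$ of $p$ and an effective divisor $\n$ prime to $v$. Let $\X_n$ be the finite group of Galois characters of $K$ whose order divides $m$ and whose conductor divides $\n v^n$.

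\begin{theorem}[The Non-vanishing Theorem]\label{t:main}
Suppose that $p$ is odd and that $A$ is potentially ordinary at $v$. Then
$$\lim_{n\to\infty}\frac{|\{\chi\in\X_n : L(A,\chi,1)=0\}|}{|\X_n|}=0.$$
\end{theorem}

For $K=\F_q(t)$, $v=\infty$, $\n=1$ and $m=p$, these are the characters of the extensions $y^p-y=f(t)$, where $f$ is a polynomial of degree less than $n$. The constant field is fixed. Nothing is assumed about its size, the dimension or endomorphisms of $A$, the group scheme $A[p]$, or the reduction at other places.

Monodromy methods give non-vanishing results for $L$-functions of any degree once the constant field is allowed to grow; see Katz \cite{katz} and, for characters of order prime to $p$, Ulmer \cite{ulm}. For fixed $q$, moments of the Artin--Schreier $L$-functions $L(\chi,s)$ themselves are computed in \cite{fjl}. The closest density one results are Smith's theorems over number fields \cite{smi}, which impose conditions on the torsion module, and the theorems of Koymans, Pagano and Shusterman \cite{kps} and of Shen \cite{shen} on quadratic Dirichlet $L$-functions in odd characteristic. Their proofs vary the ramified primes, so they do not apply to our families. For fixed $q$ and arbitrary $A$, we know of no earlier result giving even one non-vanishing twist of order $p$ ramified only at $v$.

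The theorem yields diophantine stability, in the sense of Mazur and Rubin \cite{mr}, at the characteristic and with density one.

\begin{theorem}\label{t:stab}
Keep the hypotheses of Theorem \ref{t:main}.
\begin{enumerate}
\item[(a)] Among the cyclic extensions $L/K$ of degree $p$ with conductor dividing $\n v^n$, the proportion with $A(L)=A(K)$ tends to $1$.
\item[(b)] If $L_n/K$ is the abelian extension cut out by $\X_n$, then $\rank A(L_n)=o([L_n:K])$.
\end{enumerate}
\end{theorem}

In characteristic $2$ the root number intervenes. Here we reach the expected bound under a hypothesis on the $2$-torsion.

\begin{theorem}\label{t:two}
Let $p=m=2$. Suppose that $A$ is potentially ordinary at $v$ and that the Galois module $A[2](\bar K)$ is absolutely irreducible. Then the proportion of $\chi\in\X_n$ for which the twist $A_\chi$ has $2^\infty$-Selmer corank at least $2$ tends to $0$. So does the proportion for which $A_\chi$ has root number $+1$ and $L(A,\chi,1)=0$.
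\end{theorem}

We do not treat non-ordinary places $v$, or the family of all characters ordered by conductor, and we obtain no rate of convergence.

The proof describes the Selmer groups of all the twists by one matrix over a group ring, whose size does not depend on $n$. This rests on the fact, due to Tan \cite{tan} for good reduction, that local points at an ordinary place become $p$-divisible over the perfect closure, up to finite index. The $p$-adic digits of the matrix are polynomial functions of the character. Their leading multilinear forms are height pairings, and we show by Kummer theory that these forms have large rank. The use of iterated differences is Smith's idea \cite{smi}, and testing a fixed pair of classes at every level is also the scheme of \cite{shen}, which builds on \cite{kps}. To avoid hypotheses on $A[p]$ we adapt the lattice to the Selmer class, in the spirit of Ribet's lemma \cite{rib}.

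Section \ref{s:sel} deduces the three theorems from a density statement, Theorem \ref{t:dens}, which is proved in Section \ref{s:dens}.

The following notation is used throughout. We write $K_s\subset\bar K$ for a separable and an algebraic closure, $G_K$ for the Galois group, and $G_w$ for a decomposition group at a place $w$. Cohomology is flat cohomology. We write $M^\vee=\Hom(M,\Q/\Z)$, $N^D$ for a Cartier dual, $B^t$ for a dual abelian variety and $V$ for the Verschiebung. The group $\cU=K_s^\times/K_s^{\times p}$ is written additively.

We always assume that $A$ is potentially ordinary at $v$; in particular $A$ is ordinary. Choose a finite set $\Sigma$ of places, containing the support of $\n$ but not $v$, such that $A$ has good ordinary reduction on the affine curve $U$ obtained by removing $\Sigma$ and $v$. Let $p^a$ be the largest power of $p$ dividing $m$ and let $\zeta$ be a primitive $p^a$-th root of unity. Put $\O=\Z_p[\zeta]$ and $\pi=\zeta-1$. Let $\X_n^\circ\subset\X_n$ consist of the characters with values in $\langle\zeta\rangle$ that are trivial on $G_w$ for all $w\in\Sigma$, and put $\X^\circ=\bigcup_n\X_n^\circ$. A subset of $\X^\circ$ is \emph{negligible} if its density in $\X_n^\circ$ tends to $0$.

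\section{The Selmer groups of twists}\label{s:sel}

\subsection{Ordinary group schemes}
A finite flat commutative group scheme $N$ of $p$-power order, over $U$ or over a field, is \emph{ordinary} if it is an extension of an \'etale group $N^\et$ by a multiplicative group $N^\mu$. Both parts are exact functors of $N$. There is no non-zero homomorphism from an \'etale group to a multiplicative one, so a splitting of $N$ is unique if it exists. Subgroups of the generic fibre will be extended over $U$ by closure.

For a subgroup $P\subset N_{K_v}$, let $\coh^i(N,P)$ be the cohomology of the mapping fibre of
$$R\Gamma(U,N)\longrightarrow R\Gamma(K_v,N/P).$$
Then $\coh^1(N,P)$ classifies $N$-torsors over $U$ with a reduction to $P$ over $K_v$. Taking a further fibre over $\bigoplus_{w\in\Sigma}R\Gamma(K_w,N)$ defines $\coh^i_c(N,P)$. In particular $\coh^i_c(N,0)=\coh^i_c(U,N)$. We omit $P$ from the notation when $P=N^\mu$. Thus $\coh^0(N)=0$, and $\coh^1(N)$ classifies torsors together with a point over the perfect closure of $K_v$, that is, a $\bar K$-point fixed by $G_v$.

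We use three duality theorems.
\begin{enumerate}
\item[(D1)] $\coh^{3-i}_c(U,N)=\coh^i(U,N^D)^\vee$ (\cite[III.8.2]{adt}, \cite{dh}).
\item[(D2)] $\coh^{2-i}(K_w,N)$ and $\coh^i(K_w,N^D)$ are Pontryagin dual, and the latter is discrete if $N^D$ is \'etale \cite[III.6.10]{adt}.
\item[(D3)] For an abelian variety $B$ we have $B(K_w)=\coh^1(K_w,B^t)^\vee$, compatibly with (D2) and the Kummer sequences \cite[III.7.8]{adt}.
\end{enumerate}
The Cartier pairing vanishes on $N^\mu\times (N^D)^\mu$, so it gives cup products with values in the cohomology of the pair $(\mu_p,0)$. Since $(N^\mu)^D=(N^D)^\et$, the five lemma with (D1) and (D2) gives
\begin{equation}\label{e:dual}
\coh^2_c(N)=\coh^1(N^D)^\vee .
\end{equation}

We also use Raynaud's uniformization \cite[Ch.~III]{fc}. Let $B$ have split semi-abelian reduction over a complete discretely valued field $K'$ with maximal ideal $\m$. Then $B(K')$ is a quotient of $J(K')$, where $J$ is an extension of an abelian scheme by a split torus $\T$ over the ring of integers. This description is compatible with $V$. We write $\hat J$ for the formal group of $J$ and $\hat J^\mu$ for its largest multiplicative formal subgroup.

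\subsection{Lattices}
Write $1=\sum_i\ve_i$ as a sum of primitive orthogonal idempotents of the semisimple algebra $\End(A)\otimes\Q_p(\zeta)$. Fix $\ve=\ve_i$. Let $B$ be an abelian variety with an action of $\Z[\zeta]$ and an equivariant quasi-isogeny to $A\otimes\Z[\zeta]$, such that $\ve\in\End(B)\otimes\Z_p$. We call the $p$-divisible group $\G=\ve B[p^\infty]$ a \emph{lattice of type $i$}. Every $p$-divisible $\O$-module isogenous to $\G$ arises in this way. When we apply $\ve$ to a group, we mean its $p$-primary or pro-$p$ part.

Attach to $\G$ the $\O[G_K]$-modules $E=T_p(\G^\et)$ and $F=\Hom_{K_s}(\mu_{p^\infty},\G^\mu)$. The spaces $E\otimes\Q$ and $F\otimes\Q$ depend only on $i$. A homomorphism of ordinary $p$-divisible groups that is divisible by $p^j$ on both parts is divisible by $p^j$, because on the $p^j$-torsion it factors through a map from an \'etale group to a multiplicative one. So the pair $(E,F)$ determines $\G$, and inclusions of pairs correspond to isogenies. We write $\G=(E,F)$. Shrinking $E$ or enlarging $F$ by a finite index, within the stable $\O$-modules, gives another lattice.

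\begin{lemma}\label{l:simple}
Each of $E\otimes\Q$ and $F\otimes\Q$ is zero or irreducible over $\Q_p(\zeta)$. If both are non-zero, then $\G$ does not split, and for some $w\in\Sigma$ the inertia group at $w$ acts on $F$ with infinite image.
\end{lemma}
\begin{proof}
The overconvergent Dieudonn\'e $F$-isocrystal of $A$ on $U$ is semisimple, and its endomorphisms are given by $\End(A)\otimes\Q_p$ (\cite{dj}, \cite[Theorems 1.1 and 1.2]{pal}). So $\ve$ cuts out an irreducible overconvergent $F$-isocrystal $\mathcal M$ with coefficients extended by $\zeta$. On a curve, the maximal slope quotient of an irreducible overconvergent $F$-isocrystal with a slope filtration is irreducible as a convergent $F$-isocrystal \cite[\S1.3 and \S6]{tsu2}. Apply this to $\mathcal M$ and its dual. The first assertion follows from the equivalence between unit-root $F$-isocrystals and $p$-adic representations \cite{crew}.

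Suppose that both parts are non-zero. The functor from overconvergent to convergent $F$-isocrystals is fully faithful \cite{ked}, so a splitting would contradict the irreducibility of $\mathcal M$. A representation with finite local monodromy comes from an overconvergent $F$-isocrystal \cite{tsu1}. If $F$ had this property, the slope one quotient would be a proper overconvergent quotient of $\mathcal M$, again by full faithfulness. So some inertia group has infinite image. The place lies in $\Sigma$, since $F$ is unramified on $U$ and potentially unramified at $v$.
\end{proof}

In particular there are only finitely many possibilities for $E$, and for $F$, up to scaling by powers of $\pi$.

\subsection{Selmer complexes}
Let $\G=\ve B[p^\infty]$ be a lattice. Let $R$ be a finite $\O$-module on which $\pi_1(U)$ acts through a $p$-group, with $G_w$ acting trivially for $w\in\Sigma$. Put $\G_R=\Tor_1^\O(\G,R)$. This is an ordinary group scheme over $U$. It is an exact functor of $R$, and $\G_{\O/\pi^j}=\G[\pi^j]$. For $w\in\Sigma$ we have the Kummer sequence
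$$0\longrightarrow \ve B(K_w)\otimes_\O R\longrightarrow \coh^1(K_w,\G_R)\longrightarrow \Tor_1^\O(\ve\coh^1(K_w,B),R)\longrightarrow0 .$$
Denote its first term by $\cL_w(R)$.

We follow Nekov\'a\v r's construction \cite{nek}. Compute flat cohomology by Godement complexes $C^\bullet$, which are exact functors of the sheaf. Let $C_w^+(R)\subset C^\bullet(K_w,\G_R)$ consist of all $0$-cochains and of the $1$-cocycles with class in $\cL_w(R)$. The first term of the Kummer sequence is right exact in $R$ and the last is left exact, so $C^+_w$ is an exact functor. Hence the mapping fibre $\tilde C(R)$ of
$$C^\bullet(U,\G_R)\oplus\bigoplus_{w\in\Sigma}C^+_w(R)\longrightarrow C^\bullet(K_v,\G_R^\et)\oplus\bigoplus_{w\in\Sigma}C^\bullet(K_w,\G_R)$$
is exact in $R$. Write $\cS^i(R)$ for its cohomology. Then $\cS^0(R)=0$. The group $\cS^1(R)$ consists of the classes in $\coh^1(\G_R)$ that lie in $\cL_w(R)$ at each $w\in\Sigma$, and $\cS^2(R)$ is the cokernel of $\bigoplus_w\cL_w(R)\to\coh^2_c(\G_R)$.

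Let $\cS^*(R)\subset\coh^1(\G_R^D)$ consist of the classes orthogonal to every $\cL_w(R)$. By (D3) it is the group $\cS^1$ formed with $B^t$ and $R^\vee$.

\begin{lemma}\label{l:fin}
The groups $\cS^1(R)$ and $\cS^*(R)$ are finite, and the cup product identifies $\cS^2(R)$ with $\cS^*(R)^\vee$.
\end{lemma}
\begin{proof}
The identification follows from (\ref{e:dual}) and (D3) by dualizing the definition of $\cS^*(R)$. For finiteness it is enough to treat $\cS^1(\F_p)$. Put $N=\G[\pi]$. The map $\cS^1(\F_p)\to\coh^1(K,N)$ has finite kernel, and its image satisfies the Kummer condition away from $v$. At $v$ the classes come from the compact group $\coh^1(K_v,N^\mu)$, which has finite image in the discrete group $\coh^1(K_v,B)$. So a subgroup of finite index maps to the usual $\pi$-Selmer group of $B$, which is finite \cite{mil70}.
\end{proof}

For $\chi\in\X^\circ$ put
$$\cS(\G,\chi)=\varprojlim_j\cS^1(\O(\chi)/\pi^j),\qquad \cS^*(\G,\chi)=\varprojlim_j\cS^*(\pi^{-j}\O(\chi)/\O(\chi)).$$
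By the long exact sequences and the vanishing of $\cS^0$, these are free $\O$-modules of finite rank, and
\begin{equation}\label{e:red}
\cS(\G,\chi)/\pi\hookrightarrow\cS^1(\F_p),\qquad \cS^*(\G,\chi)/\pi\hookrightarrow\cS^*(\F_p).
\end{equation}
Let $B_\chi$ be the twist of $B$ by $\chi$, and let $s_i(\chi)$ be the $\O$-corank of $\ve\Sel_{p^\infty}(B_\chi)$. It does not depend on the lattice.

\begin{lemma}\label{l:rank}
Both $\cS(\G,\chi)$ and $\cS^*(\G,\chi)$ have rank at least $s_i(\chi)$.
\end{lemma}
\begin{proof}
Put $B'=B_\chi$. The map $B'(K_v)\to\coh^1(K_v,B'[p^j]^\et)$ is the coboundary of $V^j$. Over a finite separable extension $K'/K_v$ we can uniformize $B'$ with $\hat J=\hat J^\mu$. The Verschiebung is an isomorphism on $\T$ and on $\hat J$, and $\T(K')$ and $\hat J(\m)$ generate a subgroup of finite index in $B'(K')$. (For good reduction this is \cite[Corollary 2.1(d)]{tan}.) By restriction and corestriction, one non-zero integer kills the image of the coboundary for all $j$. Therefore a fixed multiple of every element of the compact Selmer group $\varprojlim\ve\Sel_{p^j}(B')$ lifts to $\cS(\G,\chi)$. This proves the first bound.

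The second follows in the same way once we know that $\ve\Sel_{p^\infty}(B')$ and $\ve^t\Sel_{p^\infty}(B'^t)$ have equal coranks. Let $d_j$ be the difference of their $\Z_p$-coranks over the constant extension $K_j/K$ of degree $p^j$. Selmer groups are cotorsion over the constant $\Z_p$-extension \cite[Theorem 1.7]{ot}, so $d_j$ is bounded. It therefore suffices to prove $d_{j+1}=pd_j$, and we may take $j=0$.

Put $\G'=\ve B'[p^\infty]$, let $U_1$ be the cover of $U$ in $K_1$, and let $\mathcal T=\varprojlim\ve^t\Sel_{p^j}(B'^t/K_1)$. The duality theorems give the Poitou--Tate sequence
\begin{multline*}
0\to\ve\Sel_{p^\infty}(B'/K_1)\to\coh^1(U_1,\G')\to\bigoplus_{w\notin U_1}\ve\coh^1(K_{1,w},B')\\
\to\mathcal T^\vee\to\coh^2(U_1,\G')\to0 .
\end{multline*}
We take Herbrand quotients $h$ for $\Gal(K_1/K)$. The local term has $h=1$. Indeed, by (D3) its dual contains with finite index the points of a formal group, and these are cohomologically trivial in an unramified extension.

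The complex $R\Gamma(U_1,\G')$ has cohomology in degrees $0,1,2$, and $\coh^0$ is finite. Its group hypercohomology is $\coh^*(U,\G')$, which vanishes in large degrees, so its Tate hypercohomology is zero. Hence $h(\coh^1)=h(\coh^2)$. It follows that $\ve\Sel_{p^\infty}(B'/K_1)$ and $\mathcal T^\vee$ have the same Herbrand quotient. A module of corank $s_1$ whose invariants have corank $s_0$ has $h=p^{(s_1-ps_0)/(p-1)}$. Thus $d_1=pd_0$.
\end{proof}

\subsection{Generating classes}
Let $N$ be ordinary and killed by $p$. A class $x\in\coh^1(N)$ is the same as an extension of sheaves of $\F_p$-modules
$$0\longrightarrow N\longrightarrow X\longrightarrow\Z/p\longrightarrow0$$
together with a point $e\in X(\bar K)$ above $1$ that is fixed by $G_v$. We call $x$ \emph{generating} if no proper subgroup scheme of $X_K$ contains $e$. A class that is not generating comes from $\coh^1(N')$ for some $N'\subsetneq N$.

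\begin{proposition}\label{p:gen}
For each $i$ there is a finite set $\mathfrak L_i$ of lattices of type $i$ with the following property. If $\chi\in\X^\circ$ and $s_i(\chi)>0$, then for some $\G\in\mathfrak L_i$ an element of $\cS(\G,\chi)$ reduces to a generating class in $\cS^1(\F_p)$.
\end{proposition}
\begin{proof}
By Lemma \ref{l:rank} we can start with any lattice $\G$ and a non-zero $\mathbf x\in\cS(\G,\chi)$. Put $N=\G[\pi]$ and let $x$ be the reduction of $\mathbf x$.

Suppose that $x$ comes from $N'\subsetneq N$. Let $\G'\subsetneq\G$ be the lattice whose Tate module is the inverse image of $N'$. Since $\coh^0(N/N')=0$, the class $\mathbf x$ lifts uniquely to a compatible system $\mathbf x'$ for $\G'$. The element $\pi\mathbf x'$ is the image of $\mathbf x$ under an isogeny, so it satisfies the conditions at $\Sigma$. The obstruction to these conditions lies in the Tate module of a Weil--Ch\^atelet group, which is torsion free. Hence $\mathbf x'\in\cS(\G',\chi)$. We call this step \emph{shrinking}.

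A sequence of shrinkings meets the scalar multiples of a given lattice only finitely often, since otherwise $\mathbf x$ would be infinitely divisible. If $E=0$ or $F=0$, there are finitely many lattices up to scaling, and the proposition follows.

Suppose now that $E$ and $F$ are non-zero. Define the \emph{gap} of $\G$ as the largest $j$ such that $\G[\pi^j]$ splits, or equivalently such that $(E,\pi^jF)$ is a lattice. It is finite by Lemma \ref{l:simple}, and replacing $E$ by $\pi E$ raises it by one. Up to scaling, there are finitely many lattices of each gap.

By Lemma \ref{l:gap} below, there is a $j_0$ such that whenever the gap exceeds $j_0$ we can shrink $F$ and keep $E$. This can be done only finitely many times in a row, because $(E,\pi^jF)$ is not a lattice for large $j$. When the gap is at most $j_0$ and $x$ is not generating, we shrink in any way. The process passes only finitely often through lattices of gap at most $j_0$. So it stops at one of them, with $x$ generating. We take for $\mathfrak L_i$ representatives of these lattices up to scaling.
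\end{proof}

The next proof uses divisibility by powers of the Verschiebung, as R\"ossler does in \cite{ros}.

\begin{lemma}\label{l:gap}
Suppose that $E$ and $F$ are non-zero. There is a $j_0\geq1$ such that, for every lattice $\G$ of type $i$ and gap greater than $j_0$ and every $\chi\in\X^\circ$, the reduction of any $\mathbf x\in\cS(\G,\chi)$ comes from a subgroup $N^\et\times N'$ of $N=\G[\pi]$ with $N'\subsetneq N^\mu$.
\end{lemma}
\begin{proof}
We may fix a lattice $\G_1=(E_1,F)=\ve B[p^\infty]$ of gap one and assume that $\G=(\pi^jE_1,F)$. Let $\mathbf x_1\in\cS(\G_1,\chi)$ be the image of $\mathbf x$. Both $\G[\pi]$ and $\G_1[\pi]$ split, with the same factor $N^\mu$. The reductions of $\mathbf x$ and $\mathbf x_1$ have the same component
$$\eta\in\coh^1(U,N^\mu)\subset (F/\pi F)\otimes\cU .$$
By Lemma \ref{l:fin} for $\G_1$, there are finitely many possible $\eta$. The linear forms on $F/\pi F$ that kill $\eta$ make up a Galois submodule, and $\eta$ comes from the subgroup $N'$ which they cut out. So it suffices to show that an $\eta$ which occurs for infinitely many $j$ is killed by a non-zero linear form.

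Take $w$ as in Lemma \ref{l:simple}. Let $K'$ be a finite separable extension of the completed maximal unramified extension of $K_w$, over which $B$ is semistable and $F/\pi F$ is constant. The cocharacters of $\ve\hat J^\mu$ form a saturated submodule $F_w\subset F$ on which the Galois group of $K'$ acts trivially. Hence $F_w\neq F$. Choose a linear form $b\ne0$ on $F/\pi F$ that kills $F_w$, and consider
$$\beta:B(K')\longrightarrow\coh^1(K',B[\pi])\longrightarrow\coh^1(K',N^\mu)\xrightarrow{\ b\ }K'^\times/K'^{\times p}\xrightarrow{\ d\log\ }\Omega_{K'} .$$
This homomorphism kills $pB(K')$, $\T(K')$ and $\hat J^\mu(\m)$. It is continuous, since near the origin it has the form $Q\mapsto d\log f(Q)$ for a rational function $f$ with $f(0)=1$.

At $w$ the class $\mathbf x_1$ is the Kummer class of a point $Q\in\ve B(K_w)$, and $\beta(Q)=d\log b(\eta)$. The \'etale part of this class vanishes modulo $\pi^j$. So $Q\in V^k B^{(p^k)}(K_w)$ whenever $p^k$ divides $\pi^j$. The residue field of $K'$ is algebraically closed, so the uniformization gives
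$$B^{(p^k)}(K')=pB^{(p^k)}(K')+\T^{(p^k)}(K')+\hat J^{(p^k)}(\m).$$
On the special fibre of $\hat J/\hat J^\mu$ the differential of $V$ is nilpotent. So on this quotient and its Frobenius twists, a fixed power of $V$ carries points with coordinates in $\m^u$ to points with coordinates in $\m^{u+1}$. It follows that $V^k\hat J^{(p^k)}(\m)\subset\hat J^\mu(\m)+\hat J(\m^{u(k)})$, where $u(k)\to\infty$.

If $\eta$ occurs for infinitely many $j$, then $d\log b(\eta)\in\beta(\hat J(\m^u))$ for all $u$. By continuity $d\log b(\eta)=0$. As $K'/K$ is separable, $b(\eta)=0$ in $\cU$.
\end{proof}

\subsection{The proofs of Theorems \ref{t:main}, \ref{t:stab} and \ref{t:two}}
We now state the result to be proved in Section \ref{s:dens}.

\begin{theorem}[The Density Theorem]\label{t:dens}
Let $\G$ be a lattice, put $N=\G[\pi]$, and let $x\in\cS^1(\F_p)$ be generating. There is a subspace $D\subset\cS^*(\F_p)$ with the following properties.
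\begin{enumerate}
\item[(a)] $D$ embeds in $\Hom_{G_K}(N(\bar K),N^D(\bar K))$, and $D=0$ if $p$ is odd.
\item[(b)] If $y\in\cS^*(\F_p)$ and $y\notin D$, then the set of $\chi\in\X^\circ$ for which $x$ lifts to $\cS(\G,\chi)$ and $y$ lifts to $\cS^*(\G,\chi)$ is negligible.
\end{enumerate}
\end{theorem}

Let $\delta_i$ be the largest dimension of $D$ as $\G$ runs over $\mathfrak L_i$ and $x$ over the generating classes, with $\delta_i=0$ if there are none. Suppose that $s_i(\chi)>\delta_i$. Proposition \ref{p:gen} gives $\G\in\mathfrak L_i$ and a generating class $x$ that lifts. By Lemma \ref{l:rank} and (\ref{e:red}), some $y\notin D$ lifts as well. There are finitely many triples $(\G,x,y)$. Therefore
\begin{equation}\label{e:neg}
\{\chi\in\X^\circ:s_i(\chi)>\delta_i\}\ \text{ is negligible.}
\end{equation}

The group $\X^\circ$ has finite index in $\bigcup_n\X_n$. Indeed, the characters of order prime to $p$ have bounded conductor, and there are finitely many possible restrictions to each $G_w$ with $w\in\Sigma$. So for large $n$ the group $\X_n$ is a union of cosets $\chi_1\X_n^\circ$, with $\chi_1$ in a fixed finite set. We treat one coset at a time.

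\begin{proof}[Proof of Theorem \ref{t:main}]
Replace $A$ by its Weil restriction from the field cut out by $\chi_1$. The hypotheses are preserved, and the new $L(A,\chi,s)$ is a product of twists of the old $L$-function, one of them by $\chi_1\chi$. All factors are holomorphic at $s=1$. So we may assume that $\chi_1=1$.

All $\delta_i$ vanish. By (\ref{e:neg}), the twist $B_\chi$ of $B=A\otimes\Z[\zeta]$ has finite $p^\infty$-Selmer group outside a negligible set. By Kato and Trihan \cite{kt}, this finiteness is equivalent to $L(B_\chi,1)\neq0$. Finally $L(B_\chi,s)=\prod_\sigma L(A,\chi^\sigma,s)$, where $\sigma$ runs over $\Gal(\Q(\zeta)/\Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stab}]
The preceding proof shows that the $\chi$-part of $A(L_n)\otimes\mathbb C$ is zero for a proportion of $\chi\in\X_n$ tending to $1$. Its dimension is bounded independently of $\chi$ and $n$, by Lemma \ref{l:rank} and (\ref{e:red}). This gives (b). Taking $m=p$, it also shows that $A(L)/A(K)$ is finite for almost all $L$ in (a).

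Over a finite extension of $K_v$ the torsion of $A(K_s)$ is tamely ramified. Indeed, the prime-to-$p$ part is tame by semistability, and the $p$-part is unramified by ordinarity. So only finitely many of the fields $L$ lie in the field generated by this torsion. For the others, $A(L)$ and $A(K)$ have the same torsion.

Suppose that $L$ has both properties, and let $Q\in A(L)\setminus A(K)$. Then $\sigma\mapsto\sigma Q-Q$ is a homomorphism from $\Gal(L/K)$ to $A(K)$, so $pQ\in A(K)$. As $A(K)/pA(K)$ is finite, only finitely many fields $L=K(Q)$ arise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
Replace $A$ by its quadratic twist by $\chi_1$; this does not change $A[2]$. By irreducibility, and because $A^t$ is isogenous to $A$, each of $N(\bar K)$ and $N^D(\bar K)$ is zero or isomorphic to $A[2](\bar K)$, for every lattice. Exactly one type has a non-zero \'etale part, and exactly one has a non-zero multiplicative part. If they coincide, there is one type and $\delta_1\leq1$ by absolute irreducibility. Otherwise there are two types and $\delta_1=\delta_2=0$. The first assertion follows from (\ref{e:neg}).

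The Selmer corank has the same parity as the order of vanishing of the $L$-function \cite{ty}. So a twist with root number $+1$ and corank at most $1$ has corank $0$, and then $L(A,\chi,1)\ne0$ by \cite{kt}.
\end{proof}

\section{Heights and multilinear forms}\label{s:dens}

\subsection{Kummer theory}
Let $N$ be an ordinary group scheme over $K$ killed by $p$. For $a\in N(\bar K)=N^\et(K_s)$, the fibre of $N$ above $a$ is an $N^\mu$-torsor over $K_s$, which becomes trivial over a purely inseparable extension. A point $b\in N^D(\bar K)$ is a homomorphism $N^\mu\to\mu_p$ over $K_s$. Pushing the torsor out along $b$ gives
$$\kappa_N(a,b)\in\coh^1(K_s,\mu_p)=\cU .$$
This is the Serre--Tate pairing modulo $p$. It is bilinear and $G_K$-equivariant, and for $f:N\to N'$ we have
\begin{equation}\label{e:funct}
\kappa_{N'}(fa,b)=\kappa_N(a,f^Db).
\end{equation}
Let $W\subset N^D(\bar K)$ be a Galois submodule, with annihilator $W^\perp\subset N^\mu$. If $\kappa_N(N(\bar K),W)=0$, then $N/W^\perp$ splits over $K_s$, and by uniqueness it splits over $K$. In that case
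\begin{equation}\label{e:split}
N\text{ has a subgroup }N'\text{ with }N'(\bar K)=N(\bar K)\text{ and }N'^\mu=W^\perp .
\end{equation}

Now let $N$ be defined over $U$. Let $x\in\coh^1(N)$ and $y\in\coh^1(N^D)$ correspond to $(X,e)$ and $(Y,e')$. We have $X^D(\bar K)=N^D(\bar K)$ and $Y^D(\bar K)=N(\bar K)$. Define cocycles on $G_K$ and linear maps to $\cU$ by
\begin{align*}
c_x(g)&=ge-e, & \lambda_x(b)&=\kappa_X(e,b)\quad (b\in N^D(\bar K)),\\
c_y(g)&=ge'-e', & \lambda_y(a)&=\kappa_{Y^D}(a,e')\quad (a\in N(\bar K)).
\end{align*}
Both $c_y$ and $\lambda_y$ are additive in $y$. For fixed $x$ we obtain two subspaces
$$D^\pm=\{y\in\coh^1(N^D):\lambda_y(c_x(g))\pm\lambda_x(c_y(g))=0\text{ for all }g\in G_K\}.$$

\begin{lemma}\label{l:deg}
If $x$ is generating, then each $D^\pm$ embeds in $\Hom_{G_K}(N(\bar K),N^D(\bar K))$. If moreover $p$ is odd, then $D^+\cap D^-=0$.
\end{lemma}
\begin{proof}
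We make three observations.
\begin{enumerate}
\item[(i)] The conjugates of $e$ span $X(\bar K)$, since the inverse image of their span under $X\to X^\et$ is a subgroup containing $e$. Hence the $c_x(g)$ span $N(\bar K)$.
\item[(ii)] A Galois submodule $W\subset N^D(\bar K)$ killed by $\lambda_x$ is zero. Indeed, equivariance and (i) give $\kappa_X(X(\bar K),W)=0$. The subgroup of $X$ supplied by (\ref{e:split}) contains $e$, so it equals $X$.
\item[(iii)] If $c_y=0$ and $\lambda_y=0$, then $y=0$. Indeed, (\ref{e:split}) for $Y^D$ and $W=\F_pe'$ shows that $e'$ extends to a homomorphism $Y^D\to\mu_p$ over $K$. Thus $e'\in Y(K)=Y(U)$.
\end{enumerate}
Let $y\in D^\pm$. The pairs $(c_x(g),c_y(g))$ span a Galois submodule of $N(\bar K)\oplus N^D(\bar K)$, on which $\lambda_y(a)\pm\lambda_x(b)=0$. By (i) and (ii), it is the graph of an equivariant map $\phi:N(\bar K)\to N^D(\bar K)$. Then $c_y=\phi\circ c_x$ and $\lambda_y=\mp\lambda_x\circ\phi$. The map $y\mapsto\phi$ is linear, and it is injective by (iii).

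If $y\in D^+\cap D^-$, then $2\lambda_x\circ\phi=0$. For odd $p$, (ii) gives $\phi=0$.
\end{proof}

\subsection{The height pairing}
The class $x\cup y\in\coh^2(\mu_p,0)$ is a version modulo $p$ of the height pairing of Mazur and Tate \cite{mt}. We study it through Grothendieck's mixed extensions \cite[IX, \S9.3]{sga}.

\begin{lemma}\label{l:cup}
If $x\cup y=0$, then for all $g\in G_K$,
$$\lambda_y(c_x(g))+\lambda_x(c_y(g))+\kappa_N(c_x(g),c_y(g))=0 .$$
\end{lemma}
\begin{proof}
Over $K_v$ the point $e'$ is a homomorphism $(Y^D)^\mu\to\mu_p$. Its kernel $P$ maps isomorphically to $N^\mu$. We get an exact sequence of pairs
$$0\longrightarrow(\mu_p,0)\longrightarrow(Y^D,P)\longrightarrow(N,N^\mu)\longrightarrow0,$$
whose connecting map is, up to sign, the cup product with $y$. So $x$ lifts to $\coh^1(Y^D,P)$. The lift is an extension $Z$ of $\Z/p$ by $Y^D$ with $Z/\mu_p=X$. Thus $Z(\bar K)=X(\bar K)$ and $Z^D(\bar K)=Y(\bar K)$.

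Over $K_v$ the fibre of $Z$ above $e$ is induced from a $P$-torsor, so its push-out along $e'$ is trivial. Since $K_v/K$ is separable, $\kappa_Z(e,e')=0$ in $\cU$. By equivariance,
$$\kappa_Z(e+c_x(g),\,e'+c_y(g))=0 .$$
Expand this, and apply (\ref{e:funct}) to the maps $Y^D\to Z\to X$.
\end{proof}

From now on $\G$, $N$ and $x$ are as in Theorem \ref{t:dens}. Put $D=D^+\cap D^-\cap\cS^*(\F_p)$. Part (a) of that theorem is Lemma \ref{l:deg}. Fix $y\in\cS^*(\F_p)$ outside $D$, and a sign $\nu=\pm1$ such that $y\notin D^\nu$. Fix also an integer $l\geq1$ with $(-1)^l=\nu$, and put $k=l+1$.

Let $\zeta_p\in\langle\zeta\rangle$ have order $p$. Let $\Psi_n$ be the space of homomorphisms $\psi:G_K\to\F_p$ with $\zeta_p^\psi\in\X_n^\circ$. Their union is the infinite group
$$\Psi=\ker\Bigl(\coh^1(U,\Z/p)\to\bigoplus_{w\in\Sigma}\coh^1(K_w,\Z/p)\Bigr).$$
Let $G_v^0\subset G_v$ be the open subgroup acting trivially on $N(\bar K)$ and $N^D(\bar K)$. Call $(\psi_1,\dots,\psi_l)\in\Psi^l$ \emph{independent} if the restrictions to $G_v^0$ are linearly independent. Restriction to $G_v^0$ has finite kernel on $\Psi$, because there are finitely many everywhere unramified characters of order $p$. So the proportion of independent tuples in $\Psi_n^l$ tends to $1$.

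To a tuple attach the module
$$R=\F_p[t_1,\dots,t_l]/(t_1^2,\dots,t_l^2),\qquad g\text{ acting by }\prod_{i=1}^l(1+\psi_i(g)t_i).$$
Let $\rho:R\to\F_p$ be the augmentation, and let $\iota:\F_p\to R$ send $1$ to $t_1\cdots t_l$. Then $\rho\iota=0$, and $\iota\rho$ is multiplication by $t_1\cdots t_l$. A further character $\psi=\psi_k\in\Psi$ defines in the same way the extension $R[t_k]/(t_k^2)$ of $R$ by $R$. Let $\partial_\psi:\cS^1(R)\to\cS^2(R)$ be its connecting map.

\begin{proposition}\label{p:height}
Let $(\psi_1,\dots,\psi_l)$ be independent. Suppose that $\tilde x\in\cS^1(R)$ and $\tilde y\in\cS^*(R)$ satisfy $\rho\tilde x=x$ and $\iota^D\tilde y=y$. Then $\langle\partial_\psi\tilde x,\tilde y\rangle\neq0$ for some $\psi\in\Psi$.
\end{proposition}
\begin{proof}
We first show that $\tilde x\cup\tilde y\neq0$. Choose $\tau_i\in G_v^0$ with $\psi_i(\tau_i)=1$ and $\psi_j(\tau_i)=0$ for $j\ne i$. It acts on $\G_R(\bar K)$ as the scalar $1+t_i$ and on $\G_R^D(\bar K)$ as $1-t_i$. Both $c_{\tilde x}$ and $c_{\tilde y}$ vanish on $G_v$. For $[\tau,g]=\tau g\tau^{-1}g^{-1}$, the cocycle relation therefore gives
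$$c_{\tilde x}([\tau_i,g])=t_i\,c_{\tilde x}(g),\qquad c_{\tilde y}([\tau_i,g])=-t_i\,c_{\tilde y}(g).$$
So for $g\in G_K$ and $g'=[\tau_1,[\tau_2,\dots,[\tau_l,g]\dots]]$ we have
$$c_{\tilde x}(g')=\iota\, c_x(g),\qquad c_{\tilde y}(g')=\nu\,\rho^Dc_y(g).$$
If $\tilde x\cup\tilde y=0$, apply Lemma \ref{l:cup} to $\G_R$ and $g'$. By (\ref{e:funct}) and $\rho\iota=0$, the third term vanishes and the identity reads
$$\lambda_y(c_x(g))+\nu\lambda_x(c_y(g))=0 .$$
This holds for all $g$, contrary to $y\notin D^\nu$.

The local conditions are orthogonal, so $\tilde x\cup\tilde y$ is locally trivial at $\Sigma$. It therefore lifts to an element
$$z\in\coh^2_c(U,\mu_p)=\coh^1(U,\Z/p)^\vee.$$
The extension defining $\partial_\psi$ is canonically split at $\Sigma$. So $\partial_\psi$ is, up to sign, the cup product with $\psi$, viewed as a class with compact support along $\Sigma$. Associativity gives $\langle\partial_\psi\tilde x,\tilde y\rangle=\pm z(\psi)$. If $z$ vanished on $\Psi$, then by (D2) it would come from $\bigoplus_{w\in\Sigma}\coh^1(K_w,\mu_p)$. Its image $\tilde x\cup\tilde y$ in $\coh^2(\mu_p,0)$ would then be zero.
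\end{proof}

\subsection{The Selmer matrix}
Put $\varpi=\zeta_p-1$. Let $\Gamma$ be the Galois group of the extension cut out by $\X_n^\circ$, and let $\Lambda$ be the Artinian local ring $(\O/\varpi^{k+1})[\Gamma]$. The functor $\tilde C$ is exact on finite $\Lambda$-modules. Hence $\tilde C(R)=\tilde C(\Lambda)\otimes_\Lambda R$, and the terms of $\tilde C(\Lambda)$ are flat, so free.

A complex of free modules over an Artinian local ring is homotopy equivalent to one whose differentials vanish modulo the maximal ideal. As $\cS^0(\F_p)=0$, we get a complex
\begin{equation}\label{e:min}
0\longrightarrow\Lambda^r\xrightarrow{\ M\ }\Lambda^{r^*}\longrightarrow\cdots
\end{equation}
starting in degree one, which computes all the groups $\cS^i(R)$ and their connecting maps. The numbers $r=\dim\cS^1(\F_p)$ and $r^*=\dim\cS^*(\F_p)$ do not depend on $n$. We regard $x$ as a column vector and $y$ as a row vector over $\F_p$.

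Write $M=\sum_{\gamma\in\Gamma}M_\gamma\gamma$, and let $\bar M_\gamma$ be the reduction of $M_\gamma$ modulo $\pi$. For $\psi_1,\dots,\psi_k\in\Psi_n$ and $I\subset\{1,\dots,k\}$ put
$$M_I=\sum_{\gamma\in\Gamma}\bar M_\gamma\prod_{i\in I}\psi_i(\gamma),\qquad \Phi(\psi_1,\dots,\psi_k)=y\,M_{\{1,\dots,k\}}\,x .$$
The matrix $M_I$ is multilinear in the $\psi_i$ with $i\in I$, and $M_\emptyset=0$. Let $\mathbf e$ be a non-trivial complex character of $\F_p$, and write $\mathbb E$ for an average. The \emph{bias} of the multilinear form $\Phi$ is
$$b_n=\mathbb E_{\psi_1,\dots,\psi_k\in\Psi_n}\,\mathbf e(\Phi(\psi_1,\dots,\psi_k));$$
see \cite{lov} for this notion. It equals the density in $\Psi_n^l$ of the set $\mathcal V$ of tuples for which $\Phi(\psi_1,\dots,\psi_l,\cdot)$ is identically zero. In particular it does not depend on $\mathbf e$.

\begin{lemma}\label{l:bias}
We have $b_n\to0$ as $n\to\infty$.
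\end{lemma}
\begin{proof}
Fix $n_0\le n$. Let $\mathcal V'$ be the set of tuples in $\mathcal V\cap\Psi_{n_0}^l$ such that $M_I=0$ for all $I\subset\{1,\dots,l\}$. For a set defined by multilinear equations, fixing all variables but one leaves a subspace or the empty set. So restricting one variable to $\Psi_{n_0}$ does not lower the density. Imposing the vanishing of one entry of one $M_I$ lowers it by at most a factor $p$. Therefore
\begin{equation}\label{e:bias}
b_n\leq p^{2^lrr^*}\,|\mathcal V'|/|\Psi_{n_0}|^l .
\end{equation}

Take a tuple in $\mathcal V'$, with its module $R$. The image of $M$ over $R$ is $\sum_IM_I\prod_{i\in I}t_i=0$. So the constant vector $x\in R^r$ is a class $\tilde x\in\cS^1(R)$ with $\rho\tilde x=x$. Consider the linear form on $R^{r^*}$ that sends $u$ to the coefficient of $t_1\cdots t_l$ in $yu$. By Lemma \ref{l:fin}, its restriction to $\cS^2(R)$ is a class $\tilde y\in\cS^*(R)$, and $\iota^D\tilde y=y$. Computing the connecting map in (\ref{e:min}) gives
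$$\langle\partial_\psi\tilde x,\tilde y\rangle=\Phi(\psi_1,\dots,\psi_l,\psi)=0\qquad\text{for all }\psi\in\Psi_n .$$

There are finitely many independent tuples in $\Psi_{n_0}^l$, and for each of them finitely many pairs $(\tilde x,\tilde y)$ as in Proposition \ref{p:height}. These data do not depend on $n$. Once $n$ is large, $\Psi_n$ contains for each of them a character $\psi$ with $\langle\partial_\psi\tilde x,\tilde y\rangle\ne0$. Then $\mathcal V'$ contains no independent tuple. By (\ref{e:bias}), $\limsup b_n$ is at most $p^{2^lrr^*}$ times the proportion of tuples in $\Psi_{n_0}^l$ that are not independent. Let $n_0\to\infty$.
\end{proof}

\subsection{The proof of Theorem \ref{t:dens}}
It remains to prove part (b). For $j\geq1$ put $R_j=\O(\chi)/\varpi^j$. Let $\cZ_j$ be the set of $\chi\in\X^\circ$ for which $x$ lifts to $\cS^1(R_j)$ and $y$ lifts to $\cS^*(R_j)$, the latter along the inclusion of the socle $\F_p\subset R_j$. These sets decrease with $j$, and all of them contain the set in (b). Write $\mu_n$ for the density in $\X_n^\circ$. We shall prove
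\begin{equation}\label{e:step}
\mu_n(\cZ_{k+1})\leq\frac1p\,\mu_n(\cZ_k)+|\O/\varpi^k|^{rr^*}\,b_n^{1/2^k}.
\end{equation}

For $j\leq k+1$, a character $\chi\in\X_n^\circ$ lies in $\cZ_j$ if and only if there are vectors $\mathbf x\equiv x$ and $\mathbf y\equiv y$ modulo $\pi$ such that
\begin{equation}\label{e:wit}
\chi(M)\mathbf x\equiv0,\qquad\mathbf y\chi(M)\equiv0\pmod{\varpi^j}.
\end{equation}
For $x$ this is immediate from (\ref{e:min}). For $y$, note that $\cS^2(R_j)$ is a submodule of the cokernel of $\chi(M)$ on $R_j^{r^*}$. Its characters extend to this cokernel, whose characters are given by row vectors that kill $\chi(M)$.

So $\cZ_k\cap\X_n^\circ$ is a disjoint union of at most $|\O/\varpi^k|^{rr^*}$ sets of the form
$$\mathcal A=\{\chi\in\X_n^\circ:\chi(M)\equiv M_0\pmod{\varpi^k}\}.$$
Fix one of them, and fix vectors $\mathbf x_0,\mathbf y_0$ that satisfy (\ref{e:wit}) on $\mathcal A$ with $j=k$. Put
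$$f(\chi)=\mathbf y_0\chi(M)\mathbf x_0\in\O/\pi\varpi^k .$$
On $\mathcal A$ this function takes values in $\varpi^k\O/\pi\varpi^k\O\simeq\F_p$. If $\chi\in\mathcal A\cap\cZ_{k+1}$, take $\mathbf y$ as in (\ref{e:wit}) with $j=k+1$. Then
$$f(\chi)=(\mathbf y_0-\mathbf y)\chi(M)\mathbf x_0+\mathbf y\chi(M)\mathbf x_0=0 .$$
Choose a character $\theta$ of $\O/\pi\varpi^k$ with $\theta(\varpi^ku)=\mathbf e(u\bmod\pi)$. We obtain
\begin{equation}\label{e:four}
\mu_n(\mathcal A\cap\cZ_{k+1})\leq\frac1p\sum_{u=0}^{p-1}\mathbb E_{\chi\in\X_n^\circ}\,1_{\mathcal A}(\chi)\,\theta(uf(\chi)).
\end{equation}
The term $u=0$ contributes $\mu_n(\mathcal A)/p$.

Let $u\neq0$. The function $1_{\mathcal A}$ is the average of $\theta'(\chi(M)-M_0)$ over all characters $\theta'$ of the additive group of matrices modulo $\varpi^k$. So it suffices to bound the mean of
$$H(\chi)=\theta'(\chi(M)-M_0)\,\theta(uf(\chi)).$$
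Take successive differences under the shifts $\chi\mapsto\chi\zeta_p^{\psi_i}$, for $\psi_1,\dots,\psi_k\in\Psi_n$. The $k$-th difference of $\chi(M)$ is
$$\sum_{\gamma\in\Gamma}M_\gamma\,\chi(\gamma)\prod_{i=1}^k(\zeta_p^{\psi_i(\gamma)}-1)\equiv\varpi^kM_{\{1,\dots,k\}}\pmod{\pi\varpi^k}.$$
Hence the $k$-th multiplicative difference of $H$ is $\mathbf e(u\Phi(\psi_1,\dots,\psi_k))$, independently of $\chi$. Applying the Cauchy--Schwarz inequality $k$ times, as in the theory of Gowers norms \cite{gt}, gives
$$|\mathbb E_\chi H(\chi)|^{2^k}\leq\mathbb E_{\psi_1,\dots,\psi_k}\,\mathbf e(u\Phi(\psi_1,\dots,\psi_k))=b_n .$$
Summing (\ref{e:four}) over the sets $\mathcal A$ proves (\ref{e:step}).

By Lemma \ref{l:bias},
$$\limsup_n\mu_n(\cZ_{k+1})\leq\frac1p\limsup_n\mu_n(\cZ_k).$$
This holds for the infinitely many $k=l+1$ with $(-1)^l=\nu$. Since the $\cZ_j$ decrease, their upper densities tend to $0$, and the set in (b) is negligible. \qed

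\end{document}
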